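\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Mb}{\overline{M}}
\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\lra}{\longrightarrow}

\title{On the completeness of Pixton's relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Pixton's relations do not span the relations among tautological classes in the rational cohomology of $\Mb_{g,n}$, for every $g \geq 81$ and $n = 18g-15$. The missing relations express a product of Gross--Schoen classes by tautological classes on the boundary. Consequently, either Pixton's conjecture also fails in the Chow ring, or there is a non-zero tautological cycle which is homologically trivial.
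\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of the intersection theory of the moduli space $\Mb_{g,n}$ of stable curves is concerned with its \emph{tautological classes}, which are spanned by boundary strata decorated with monomials in the $\kappa$- and $\psi$-classes. The decorated strata form a basis of a graded ring, the \emph{strata algebra} $\cS_{g,n}$, and there are homomorphisms
\[\cS_{g,n} \lra CH^*(\Mb_{g,n})_\bQ \lra H^{2*}(\Mb_{g,n};\bQ).\]
The images of $\cS_{g,n}$ are the tautological rings $R^*(\Mb_{g,n})$ and $RH^*(\Mb_{g,n})$, and we write $q$ for the composition. It is a central problem in the subject to find all relations between these generators, cf.\ \cite{Pan}.

Pixton \cite{Pix} proposed an answer. He defined an explicit ideal $\cP_{g,n} \subset \cS_{g,n}$, extending the Faber--Zagier relations on $M_g$, and conjectured that it is the ideal of all relations. It was shown to vanish in cohomology by Pandharipande--Pixton--Zvonkine \cite{PPZ}, and in the Chow ring by Janda \cite{JandaP1}. Completeness may be asked for in the Chow ring, as Pixton originally did, or in cohomology. The cohomological form $\cP_{g,n} = \ker(q)$ is equivalent to the Chow form together with injectivity of $R^* \to RH^*$, which is another open question.

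There has been much evidence for both forms. They hold in genus $0$ and $1$ \cite{Keel, Pet}. Canning--Larson--Schmitt \cite{CLS} have verified completeness for some spaces of curves of compact type whose tautological rings are not Gorenstein. The relations obtained from generically semisimple cohomological field theories \cite{JandaFrob} and from the double ramification cycle \cite{CJ} all lie in $\cP_{g,n}$, and we know of no earlier example of a relation which does not.

In this paper we will show that the cohomological form of the conjecture is false.

\subsection{Some stable cohomology}\label{sec:stable}

Let $\cC_g^n$ be the $n$-fold fibre power of the universal curve over $M_g$. It carries the classes $\kappa_a$, the relative canonical classes $K_j$, and the diagonals $\Delta_{jk} = \Delta_{kj}$. Let $\cT_n$ be the graded $\bQ[\kappa_1, \kappa_2, \ldots]$-algebra generated by symbols $K_j$ and $\Delta_{jk}$ of degree $1$, subject to
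\begin{equation}\label{eq:rels}
\Delta_{jk}K_j = \Delta_{jk}K_k, \qquad \Delta_{jk}^2 = -\Delta_{jk}K_j, \qquad \Delta_{jk}\Delta_{kl} = \Delta_{jk}\Delta_{jl}.
\end{equation}
For a non-empty subset $A \subset [n] = \{1, \ldots, n\}$, write $\Delta_A$ for the product of the $\Delta_{jk}$ along a spanning tree of $A$, and $K_A$ for $K_j$ with $j \in A$. For a partition $P$ of $[n]$ write $\Delta_P = \prod_{A \in P}\Delta_A$. The \emph{monomials}
\[\kappa_{a_1} \cdots \kappa_{a_s} \cdot \Delta_P \cdot \prod_{A \in P} K_A^{m_A}\]
are thus indexed by labelled partitions. By theorems of Looijenga \cite{Loo} and Madsen--Weiss \cite{MW} they form a basis of $\cT_n$, and for fixed $n$ and $d$ the map
\begin{equation}\label{eq:stable}
\cT_n^d \lra H^{2d}(\cC_N^n;\bQ)
\end{equation}
is an isomorphism for all large enough $N$.

The generators also make sense on $\Mb_{g,n}$ for $g \geq 2$. We pull back $\kappa_a$ from $\Mb_g$, take $K_j$ to be the pullback of $\psi_1$ from $\Mb_{g,1}$, and take $\Delta_{jk}$ to be the pullback of the divisor in $\Mb_{g,2}$ on which the two points lie on a rational tail. This gives a homomorphism $t \mapsto [t] \colon \cT_n \to RH^*(\Mb_{g,n})$. Each $[t]$ has an expansion $\tilde t \in \cS_{g,n}$ into decorated strata, see Section \ref{sec:expansion}.

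\subsection{Gross--Schoen classes}

Fix $g \geq 2$. Integration over the $j$th point is the operator $p_j$ on $\cT_n$ given by
\[p_j(s \cdot K_j^m) = s \cdot \kappa_{m-1}, \qquad p_j(s \cdot \Delta_{jk}) = s\]
for $s$ not involving $j$, where $\kappa_0 = 2g-2$ and $\kappa_{-1} = 0$. Put
\[o_j = \frac{K_j}{2g-2} - \frac{\kappa_1}{2(2g-2)^2}, \qquad \Pi_j(t) = t - p_j(o_j t) - o_j\, p_j(t),\]
and $\Pi = \Pi_1 \cdots \Pi_n$. The operator $\Pi_j$ is the usual K\"unneth projector onto the first cohomology of the $j$th curve, as in \cite{PTY}. For $n=3i$ we define
\[\gamma_i = \Pi\big(\Delta_{\{1,2,3\}} \Delta_{\{4,5,6\}} \cdots \Delta_{\{3i-2,3i-1,3i\}}\big) \in \cT_{3i}^{2i}.\]
Then $\gamma_1$ is the modified diagonal of Gross--Schoen \cite{GS}, and $\gamma_i$ is the product of $i$ copies of it on disjoint triples of points.

\subsection{The missing relations}

A stable graph of genus $g$ has \emph{rational tails} if it has a vertex of genus $g$, which we call \emph{central}. Let $\partial_{g,n} \subset \cS_{g,n}$ be the span of the decorated graphs which do not have rational tails, that is, of the strata lying over the boundary of $\Mb_g$.

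\begin{atheorem}\label{thm:A}
Let $g \geq 81$, $i = 6g-5$, and $n = 3i$. There is an element $z \in \cS_{g,n}$ of degree $2i$, congruent to $\tilde\gamma_i$ modulo $\partial_{g,n}$, such that
\[q(z) = 0 \in H^{4i}(\Mb_{g,n};\bQ) \qquad \text{but} \qquad z \notin \cP_{g,n} + \partial_{g,n}.\]
In particular, Pixton's relations are not complete in the cohomology of $\Mb_{g,n}$.
\end{atheorem}

\begin{remark}\mbox{}
\begin{enumerate}[(i)]
\item Pixton's relations are then also incomplete in the cohomology of the spaces $M^{ct}_{g,n}$ and $M^{rt}_{g,n}$ of curves of compact type and with rational tails. We discuss these in Section \ref{sec:variants}.
\item We do not settle the Chow form of the conjecture. If the image of $z$ in $R^*(\Mb_{g,n})$ is zero then the Chow form is false, and otherwise $R^*(\Mb_{g,n}) \to RH^*(\Mb_{g,n})$ is not injective. We do not know which of these happens.
\item We prove that the boundary terms of $z$ exist, but have no formula for them.
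\item The first case of the theorem is $\Mb_{81,1443}$, in codimension $962$. We have not tried to optimise these numbers.
\end{enumerate}
\end{remark}

\subsection{Cubic against linear growth}

Our starting point is an idea of Kupers and Randal-Williams \cite{KRW}, which builds on work of Kawazumi--Morita \cite{KM} and Garoufalidis--Nakamura \cite{GN}. They regard the cohomology of the mapping class group with coefficients in all tensor powers of $H = H_1(\Sigma_g;\bQ)$ as one functor of the set of tensor factors. They describe this functor by labelled partitions, and use Schur--Weyl duality to convert it into a ring with an action of the symplectic group. For surfaces this ring is generated by a copy of $\Lambda^3 H$, coming from the unlabelled parts of size three, and each of its relations involves a contraction with the intersection form. The corresponding theory for tautological classes on $\cC_g^n$ is due to Petersen--Tavakol--Yin \cite{PTY}.

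In \cite{KRW} this ring is used in the stable range, to study the Torelli group. We use it far outside that range. Contractions vanish on an isotropic subspace, so for $h \leq g$ the ring has the exterior algebra $\Lambda^*(\Lambda^3\bQ^h)$ as a quotient, which is non-zero up to degree $\binom{h}{3}$. Translated back into labelled partitions, this quotient becomes a linear map defined on the strata algebra. Pixton's relations turn out to be too symmetric for it to detect them.

\begin{atheorem}\label{thm:B}
If $5h < g$ and $1 \leq i \leq \binom{h}{3}$, then $\tilde\gamma_i \notin \cP_{g,3i} + \partial_{g,3i}$.
\end{atheorem}

On the other hand, over $M_g$ the class $\gamma_i$ is a twisted cohomology class of degree $i$, so it vanishes once $i$ exceeds a linear function of $g$. This does not yet give a tautological relation on $\Mb_{g,n}$, since a tautological class which is supported on the boundary might only come from non-tautological classes there. The second half of the paper deals with this.

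\begin{atheorem}\label{thm:C}
Let $g \geq 2$, and let $t \in \cT_n^d$ satisfy $\Pi t = t$ and $2d > n+6g-6$. Then $[t] \in q(\partial_{g,n})$. In particular $[\gamma_i] \in q(\partial_{g,3i})$ for all $i \geq 6g-5$.
\end{atheorem}

The proof realises part of the decomposition theorem for $\Mb_{g,n} \to \Mb_g$ by tautological correspondences. The strategy of building such correspondences one stratum at a time is that of Corti--Hanamura \cite{CH}, and the description of the summands which we use is that of de Cataldo--Migliorini \cite{dCM}. In our situation the required cycles are supplied by the invariant theory of the symplectic group.

\section{Some background on tautological classes}

Throughout we work with moduli stacks over $\bC$, and the degree of a tautological class is its codimension.

\subsection{Pixton's ideal}\label{sec:pixton}

The strata algebra has a basis of stable graphs $\Gamma$ decorated by a monomial in $\kappa$- and $\psi$-classes, whose degree at each vertex is at most the dimension of the moduli space at that vertex. The map $q$ pushes this monomial forward along the gluing map $\xi_\Gamma \colon \Mb_\Gamma \to \Mb_{g,n}$. Products of such classes, and their pullbacks and pushforwards along forgetful maps, are given by standard graph sums \cite[Appendix A]{GP}, \cite{AC}. These formulas show that $q(\partial_{g,n})$ is an ideal of $RH^*(\Mb_{g,n})$, and that these ideals are preserved by pullback and pushforward along forgetful maps.

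Pixton's basic relations are elements
\[R(g,k,r;\sigma,a_1,\ldots,a_k) \in \cS_{g,k},\]
indexed by a partition $\sigma$ and integers $a_j \geq 0$, where neither the $a_j$ nor the parts of $\sigma$ are congruent to $2$ modulo $3$; see \cite{Pix} or \cite{PPZ}. We shall not need their formula, only the following properties.
\begin{enumerate}[(P1)]
\item The element has degree $r$, and $3r \geq g + |\sigma| + \sum_j a_j$.
\item If $a_j = a_l$, then it is invariant under exchanging the markings $j$ and $l$.
\item It lies in the kernel of $q$.
\end{enumerate}
(In \cite{Pix} the inequality is strict and there is also a parity condition; either convention suits us.) By definition, $\cP_{g,n}$ is the linear span of the elements obtained by choosing a stable graph, placing a basic relation at one vertex and arbitrary basis elements at the others, and gluing.

\subsection{The stable ring on the compactification}\label{sec:expansion}

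\begin{lemma}\label{lem:hom}
The classes $K_j$ and $\Delta_{jk}$ on $\Mb_{g,n}$ satisfy \eqref{eq:rels}. The resulting homomorphism $t \mapsto [t]$ carries $p_j$ to pushforward along the map forgetting $j$.
\end{lemma}

\begin{proof}
The divisor $\Delta_{12} \subset \Mb_{g,2}$ is a copy of $\Mb_{g,1}$ on which $K_1$ and $K_2$ restrict to $\psi_1$, and its normal bundle has class $-\psi_1$. This gives the first two relations. On $\Mb_{g,3}$ the class $\Delta_{12}$ is a sum of two boundary divisors, and on each of them the maps forgetting $1$ and forgetting $2$ agree. This gives the third.

By the projection formula it remains to push forward $\Delta_{jk}$ and $K_j^m$. The first gives $1$. The second gives $\kappa_{m-1}$, because $\Mb_{g,n} \to \Mb_{g,n-1} \times_{\Mb_g} \Mb_{g,1}$ is birational and $\Mb_{g,1} \to \Mb_g$ is flat.
\end{proof}

Let $\delta_A$ be the divisor on which the markings in $A$ lie on a rational tail. Then
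\[K_j = \psi_j - \sum_{A \ni j}\delta_A, \qquad \Delta_{jk} = \sum_{A \ni j,k}\delta_A.\]
The pullback of $\kappa_a$ is found by iterating the formula $p^*\kappa_a = \kappa_a - \psi_{\mathrm{new}}^a$. These formulas, and the rules for multiplying and pulling back graphs with rational tails, involve only graphs with rational tails and do not depend on the genus of the central vertex. So for each $t \in \cT_n$ we may fix a linear combination of decorated graphs with rational tails which represents $[t]$ \emph{whatever genus $\geq 2$ is given to the central vertex}. We call this the \emph{universal expansion} of $t$. The element $\tilde t \in \cS_{g,n}$ is obtained from it by taking this genus to be $g$, and deleting the terms whose degree at some vertex exceeds the dimension. Thus $q(\tilde t) = [t]$.

\subsection{The K\"unneth projector}

Label the markings of $\Mb_{g,2n}$ by $1, \ldots, n, 1', \ldots, n'$, and let $\mathrm{pr}_1, \mathrm{pr}_2 \colon \Mb_{g,2n} \to \Mb_{g,n}$ retain the unprimed and the primed ones. Put
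\[c_0 = \prod_{j=1}^n [\Delta_{jj'} - o_j - o_{j'}] \in RH^n(\Mb_{g,2n}).\]

\begin{lemma}\label{lem:Pi}
The operator $\Pi$ is idempotent. For $t \in \cT_n$, the difference $t - \Pi t$ is a combination of monomials whose partitions have a part of size one, and
\[(\mathrm{pr}_2)_*\big(c_0 \cdot \mathrm{pr}_1^*[t]\big) = [\Pi t].\]
\end{lemma}

\begin{proof}
We have $p_j(1) = 0$, $p_j(o_j) = 1$, and $p_j(o_j^2) = 0$. Hence $t \mapsto p_j(o_j t)$ and $t \mapsto o_j p_j(t)$ are orthogonal idempotents. Both take values in the span of the monomials having $\{j\}$ as a part. As the $\Pi_j$ commute, the first two claims follow.

If $t$ does not involve $j'$ then $p_j((\Delta_{jj'} - o_j - o_{j'})t)$ is $\Pi_j t$ with $j$ renamed $j'$. Applying this for each $j$, the last claim follows from Lemma \ref{lem:hom}.
\end{proof}

\section{A functional on the strata algebra}

In this section we prove Theorem \ref{thm:B}. Fix $g$, $h$, and $i$ as in its statement, and let $n = 3i$.

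\subsection{Stabilisation}

Choose $N$ so large that \eqref{eq:stable} is an isomorphism for at most $n$ points and in degrees at most $n$. Let $x$ be a decorated graph with rational tails, with $k \leq n$ markings and of degree at most $n$. Change the genus of its central vertex to $N$, and push the resulting class forward along the proper birational map
\[\mu \colon M^{rt}_{N,k} \lra \cC_N^k.\]
Using \eqref{eq:stable} this defines $T(x) \in \cT_k$. We set $T = 0$ on $\partial_{g,k}$, and so obtain a linear map $T \colon \cS_{g,k} \to \cT_k$ in these degrees. It commutes with permutations of the markings. As $\mu_*\mu^*$ is the identity, $T$ sends the universal expansion of $t$ to $t$.

Let $\Gamma$ be a graph with rational tails and $n$ markings, whose central vertex has valence $k$. It determines a partition $Q$ of $[n]$ with $k$ parts: one for each tail, and a singleton for each marking at the central vertex. Let $\delta_Q \colon \cC_N^k \to \cC_N^n$ be the corresponding diagonal embedding. The composition of the gluing map with $\mu$ is the projection to $M^{rt}_{N,k}$ followed by $\delta_Q \circ \mu$. So if we place $x$ at the central vertex and a class $\beta$ on the product of the genus zero factors, then
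\begin{equation}\label{eq:glue}
T\big((\xi_\Gamma)_*(x \otimes \beta)\big) = \Big(\int \beta\Big) \cdot (\delta_Q)_* T(x).
\end{equation}
The map $(\delta_Q)_*$ sends monomials to monomials. It replaces each of the $k$ points by the corresponding part of $Q$, and keeps all labels.

\subsection{Colouring the points}

Let $e_1, \ldots, e_h$ be a basis of $\bQ^h$, and regard $x_{abc} = e_a \wedge e_b \wedge e_c$ as an odd generator of the exterior algebra $\Lambda^*(\Lambda^3\bQ^h)$. Choose $i$ distinct three-element subsets of $[h]$. Define a \emph{colouring} $\chi \colon [n] \to [h]$ by sending $\{3m-2,3m-1,3m\}$ bijectively to the $m$th subset.

If $P$ is a partition of $[n]$ into triples, list it as $(j_1,j_2,j_3), (j_4,j_5,j_6), \ldots$ and put
\[w(P) = \mathrm{sign}(j_1, \ldots, j_n) \cdot x_{\chi(j_1)\chi(j_2)\chi(j_3)} \wedge x_{\chi(j_4)\chi(j_5)\chi(j_6)} \wedge \cdots.\]
This does not depend on the listing: transposing two entries of a triple, or exchanging two triples, changes the sign of both factors. Define a linear map
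\[\ell \colon \cT_n \lra \Lambda^i(\Lambda^3\bQ^h)\]
by $\ell(\Delta_P) = w(P)$ for such $P$, and $\ell = 0$ on all other monomials.

\begin{lemma}\label{lem:ell}\mbox{}
\begin{enumerate}[(i)]
\item We have $\ell(\gamma_i) \neq 0$.
\item If $t$ is invariant under the transposition of two points of the same colour, then $\ell(t) = 0$.
\item Let $Q$ be a partition of $[n]$ with $k$ parts, of which $n_1$ are singletons. If $y \in \cT_k^r$ and $\ell((\delta_Q)_* y) \neq 0$, then $r \leq n_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Pi} we have $\ell \circ \Pi = \ell$. So $\ell(\gamma_i)$ is, up to sign, a product of $i$ distinct exterior generators, which proves (i).

If a permutation $\tau$ preserves colours then $w(\tau P) = \mathrm{sign}(\tau) w(P)$, which proves (ii).

In (iii), some $\Delta_P$ with $P$ a partition into triples must occur in $(\delta_Q)_* y$. Then $Q$ refines $P$, and $r = k - i$. Each triple of $P$ is divided by $Q$ into three singletons, into a singleton and a pair, or not at all. In these three cases it contributes $2$, $1$, or $0$ to $k-i$, and $3$, $1$, or $0$ to $n_1$.
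\end{proof}

\subsection{Vanishing on Pixton's ideal}

\begin{proposition}\label{prop:vanish}
The map $\ell \circ T$ vanishes on the degree $2i$ part of $\cP_{g,n} + \partial_{g,n}$.
\end{proposition}

\begin{proof}
It vanishes on $\partial_{g,n}$ by definition. Let $v$ be one of the elements spanning $\cP_{g,n}$, built on a graph $\Gamma$. If $\Gamma$ does not have rational tails then $v \in \partial_{g,n}$. If it does, and the basic relation is at a vertex of genus zero, then $T(v) = 0$ by \eqref{eq:glue} and (P3).

There remains the case of a basic relation $R(g,k,r;\sigma,a_1,\ldots,a_k)$ at the central vertex. Suppose that $\ell(T(v)) \neq 0$, and let $J \subset [n]$ be the set of markings attached directly to the central vertex. For $j \in J$ write $a_j$ for the parameter of the corresponding leg. By \eqref{eq:glue} and Lemma \ref{lem:ell} (iii) we have $r \leq |J|$.

If two markings $j,l \in J$ have $a_j = a_l$, then by (P2) their transposition fixes $v$. By Lemma \ref{lem:ell} (ii) they must have different colours. Thus each value is taken by at most $h$ of the $a_j$ with $j \in J$. The only allowed values less than $3$ are $0$ and $1$, so (P1) gives
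\[g \leq 3r - \sum_{j \in J} a_j \leq \sum_{j \in J}(3-a_j) \leq 3h + 2h.\]
This contradicts $5h < g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The terms deleted from the universal expansion of $\gamma_i$ to form $\tilde\gamma_i$ are killed by $\ell \circ T$. For those whose degree is too large at a vertex of genus zero this follows from \eqref{eq:glue}. The others have degree $r > 3g-3+k \geq n_1$ at the central vertex, so Lemma \ref{lem:ell} (iii) applies. Hence
\[\ell(T(\tilde\gamma_i)) = \ell(\gamma_i) \neq 0,\]
and the theorem follows from Proposition \ref{prop:vanish}.
\end{proof}

\section{Tautological correspondences}

In this section we prove Theorem \ref{thm:C}. Membership of a rational class in a rational subspace can be tested after extending scalars, so we use cohomology and tautological classes with complex coefficients.

Here is an outline. The cohomology of $\Mb_{g,n}$ is a sum of intersection cohomology groups of the closed strata of $\Mb_g$. The class $[t]$ would vanish if it lay in the summand singled out by the K\"unneth projector, as its degree is too large. The correspondence $c_0$ fixes $[t]$, but we have no control over its action on the summands supported on the boundary. We will cancel that action by subtracting a tautological correspondence supported on the boundary.

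\subsection{Invariant classes on fibres}

\begin{lemma}\label{lem:invariants}
Let $2g'-2+k > 0$, and let $F$ be the fibre of $\Mb_{g',k+m} \to \Mb_{g',k}$ over a smooth pointed curve $(C,y_1,\ldots,y_k)$. Then $\pi_1(M_{g',k})$ acts semisimply on $H^*(F)$, and every invariant class is the restriction of a tautological class.
\end{lemma}

\begin{proof}
The variety $F$ is smooth and projective. A stratum of $\Mb_{g',k+m}$ meeting $F$ has a graph $\Gamma$ consisting of a main vertex, which carries the curve $C$, and trees of rational curves attached to it. The main vertex has $k+j$ special points, of which $k$ are the $y_l$. Let $F_\Gamma$ be the fibre of $\Mb_\Gamma \to \Mb_{g',k}$, and let $\varphi_\Gamma \colon F_\Gamma \to C^j$ record the other $j$ special points.

The open stratum of $F_\Gamma$ is a product of a configuration space of $C \setminus \{y_1, \ldots, y_k\}$ with spaces $M_{0,s}$, so it is open in the product of $C^j$ with an affine space. The pure part of its cohomology is therefore the image of $H^*(C^j)$. Now filter $F$ by closed unions of strata. The long exact sequences in Borel--Moore homology are right exact on the parts of lowest weight, so by induction the map
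\[\sum_\Gamma (\xi_\Gamma)_*\varphi_\Gamma^* \colon \bigoplus_\Gamma H^*(C^{j}) \lra H^*(F)\]
is surjective. It is defined in families over $M_{g',k}$, so is equivariant. The fundamental group acts on the source through its surjection to $\mathrm{Sp}_{2g'}(\mathbb{Z})$, by an algebraic representation. Thus source and target are semisimple, and the map is surjective on invariants.

By Zariski density and the first fundamental theorem of invariant theory, the invariants in $H^*(C^j)$ are generated by the point classes and the diagonals. Their pullbacks along $\varphi_\Gamma$ are restrictions of tautological classes. Indeed, $\psi_{k+1}$ on $\Mb_{g',k+1}$ has degree $2g'-2+k \neq 0$ on $C$. The fibre of $\Mb_{g',k+2}$ is the blow-up of $C^2$ at the points $(y_l,y_l)$, and on it the pullback of the diagonal is a sum of boundary divisors. Finally, $(\xi_\Gamma)_*$ commutes with restriction to the fibre, as its source and target are smooth over $M_{g',k}$.
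\end{proof}

\subsection{The decomposition theorem}

Write $B = \Mb_g$ and $Y = \Mb_{g,n}$, let $\pi \colon Y \to B$ be the forgetful map, and put $\cF = R\pi_*\bC$. The map $\pi$ is representable and projective. Both stacks are stratified by topological type, these are normal crossing stratifications, and each stratum of $Y$ maps submersively onto a stratum of $B$. So $\cF$ is constructible for the stratification of $B$, by Thom's isotopy lemma.

The decomposition theorem (\cite{BBD}, and \cite{Sun} for stacks) now gives an isomorphism
\begin{equation}\label{eq:decomp}
\cF \cong \bigoplus_{S}\bigoplus_j IC(\overline S, \cL_S^j)[-j].
\end{equation}
Here $S$ runs over the strata of $B$, the $\cL_S^j$ are semisimple local systems on $S$, and $IC(\overline S,\cL)$ is normalised to restrict to $\cL$ in degree zero on $S$.

Let $\iota \colon S \to B$ be the inclusion. The support and cosupport conditions show that $\iota^! \to \iota^*$ is zero on the cohomology sheaves of every summand of \eqref{eq:decomp} belonging to a stratum other than $S$. Hence there is the intrinsic description
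\begin{equation}\label{eq:image}
\cL_S^j = \mathrm{Im}\big(\cH^j(\iota^!\cF) \lra \cH^j(\iota^*\cF)\big).
\end{equation}
An endomorphism $f$ of $\cF$ therefore induces an endomorphism $f_S$ of the graded local system $\cL_S = \bigoplus_j \cL_S^j$. The $f_S$ determine the action of $f$ on the perverse cohomology sheaves of $\cF$. For the open stratum, $\cL_{M_g}^j$ is the restriction of $R^j\pi_*\bC$.

\begin{lemma}\label{lem:nilpotent}
Suppose that $f_S = 0$ for every boundary stratum $S$, and that $f$ acts as zero on $\cL_{M_g}^j$ for $j \neq n$. Then $f$ acts nilpotently on $H^k(Y)$ for $k > n+6g-6$.
\end{lemma}

\begin{proof}
The map $f$ preserves the perverse filtration of $H^k(Y)$. The associated graded is the sum of the groups $IH^{k-j}(\overline S;\cL_S^j)$, on which $f$ acts through the $f_S$. This action is zero except possibly on $IH^{k-n}(B;\cL_{M_g}^n)$, and that group vanishes because $k-n > 2\dim B$.
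\end{proof}

\subsection{Correcting along the boundary}

Write $Z = \Mb_{g,2n}$. The maps $\mathrm{pr}_1$ and $\mathrm{pr}_2$ are maps over $B$. So for $c \in H^{2n}(Z)$, pullback, cup product, and the Gysin map compose to an endomorphism $f^c$ of $\cF$, which acts on $H^*(Y)$ by
\[x \longmapsto (\mathrm{pr}_2)_*(c \cdot \mathrm{pr}_1^* x).\]

\begin{proposition}\label{prop:realise}
Let $S$ be a boundary stratum of $B$, and $\phi$ be a degree-preserving endomorphism of $\cL_S$. There is a class $c \in q(\partial_{g,2n})$ of degree $n$ with $f^c_S = \phi$, and with $f^c_{S'} = 0$ for all strata $S' \not\subset \overline S$.
\end{proposition}

\begin{proof}
Let $G$ be the stable graph of $S$, and let $e$ be its number of edges. The gluing map $\xi_G \colon \Mb_G \to B$ is finite with image $\overline S$. The preimage of $S$ is the connected open substack $M_G = \prod_v M_{g(v),k(v)}$, which is \'etale over $S$ of degree $|\mathrm{Aut}(G)|$.

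Let $Y_G$ be the disjoint union of the spaces $\Mb_\Gamma$, where $\Gamma$ is obtained by distributing the $n$ markings among the vertices of $G$. It has a gluing map $\nu \colon Y_G \to Y$ of codimension $e$, and a forgetful map $\rho \colon Y_G \to \Mb_G$. Over $M_G$ the map $\rho$ is smooth and projective of relative dimension $n$. Its fibre $F_s$ over $s \in M_G$ maps onto the corresponding fibre $Y_s$ of $\pi$. Pullback and the Gysin map for $\nu$ give morphisms
\[\cF \lra (\xi_G)_* R\rho_*\bC, \qquad (\xi_G)_* R\rho_*\bC[-2e] \lra \cF.\]
Near $S$ the second factors through $\iota_*\iota^!\cF$, as its source is supported on $\overline S$. By \eqref{eq:image} we obtain maps of local systems on $M_G$, with stalks
\[\alpha \colon H^{k-2e}(F_s) \lra (\cL_S^k)_s, \qquad \beta \colon (\cL_S^k)_s \lra H^k(F_s).\]

We first show that $\alpha$ is surjective and $\beta$ is injective. In an \'etale chart, choose a smooth slice $U$ of dimension $e$ meeting $S$ transversely at the given point. After shrinking $U$, the variety $Y_U = Y \times_B U$ is smooth of dimension $n+e$. The stalk of the map in \eqref{eq:image} is then the morphism of mixed Hodge structures
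\[H_{2n+2e-k}(Y_s)(-n-e) \cong H^k_{Y_s}(Y_U) \lra H^k(Y_s).\]
Since $F_s$ is smooth and projective and maps onto $Y_s$, the target has weights $\leq k$, and $W_{k-1}$ of it is the kernel of pullback to $F_s$ \cite[Proposition 8.2.5]{Del}. Dually, the source has weights $\geq k$, and $W_k$ of it is the image of $H^{k-2e}(F_s)$. By strictness, the image of this morphism equals the image of $W_k$ and meets $W_{k-1}$ trivially. These are the two claims.

Each component of $F_s$ is a product over the vertices of $G$ of varieties as in Lemma \ref{lem:invariants}, so $\pi_1(M_G)$ acts semisimply on $H^*(F_s)$. We may therefore choose an equivariant map
\[u \colon H^*(F_s) \lra H^{*-2e}(F_s) \quad \text{with} \quad \alpha \circ u \circ \beta = \phi_s.\]
By Poincar\'e duality, $u$ is the correspondence given by an invariant class in $H^{2n-2e}(F_s \times F_s)$.

Define $Z_G$ in the same way as $Y_G$, but with $2n$ markings. It has a gluing map $\zeta \colon Z_G \to Z$, and two forgetful maps $r_1, r_2 \colon Z_G \to Y_G$ with $\mathrm{pr}_l \circ \zeta = \nu \circ r_l$. Its fibre over $s$ maps birationally to $F_s \times F_s$, component by component. The pullback of $u$ to this fibre is invariant. The invariants of a product of groups in an external tensor product are the tensor product of the invariants, so by Lemma \ref{lem:invariants} this pullback is the restriction of a tautological class $\hat u$ on $Z_G$, of degree $n-e$. Put
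\[c = \frac{1}{|\mathrm{Aut}(G)|}\,\zeta_*\hat u \in q(\partial_{g,2n}).\]

By the projection formula, $|\mathrm{Aut}(G)| \cdot f^c$ is the composition
\[\cF \overset{\nu^*}{\lra} (\xi_G)_* R\rho_*\bC \xrightarrow{(r_2)_*(\hat u \cdot r_1^*(-))} (\xi_G)_* R\rho_*\bC[-2e] \overset{\nu_*}{\lra} \cF.\]
It is zero on stalks outside $\overline S$, so $f^c_{S'} = 0$ for $S' \not\subset \overline S$.

Over $M_G$ both $Y_G$ and $Z_G$ are smooth, so the middle map is computed fibrewise, and at $s$ it is $u$. Composing it with $\alpha$ and $\beta$ gives an endomorphism of the pullback of $\cL_S$ to $M_G$. This agrees with $\phi$ at $s$, and hence everywhere as $M_G$ is connected. Summing over the $|\mathrm{Aut}(G)|$ preimages of a point of $S$ shows that $f^c_S = \phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
First consider $f^{c_0}$ over a smooth curve $C$. The fibre of $\pi$ maps birationally to $C^n$, and the fibre of $Z$ maps birationally to the square of the fibre of $\pi$. The class $c_0$ is pulled back from $C^n \times C^n$, where it is the K\"unneth projector onto $H^1(C)^{\otimes n}$. So on the cohomology of the fibre, $f^{c_0}$ pushes forward to $C^n$, applies this projector, and pulls back. In particular it is zero on $\cL_{M_g}^j$ for $j \neq n$.

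List the boundary strata of $B$ in order of non-increasing dimension. Starting from $c_0$, use Proposition \ref{prop:realise} to cancel the action on $\cL_S$ for each of them in turn. The correction made at $S$ affects neither the open stratum nor the earlier strata, as these are not contained in $\overline S$. We end with a class $c = c_0 - c'$, where $c' \in q(\partial_{g,2n})$, such that $f^c$ satisfies the hypotheses of Lemma \ref{lem:nilpotent}. As $2d > n+6g-6$, there is an $m$ with
\[(f^c)^m[t] = 0.\]

By Section \ref{sec:pixton}, the operator $f^c$ preserves $q(\partial_{g,n})$, and $f^{c'}$ sends all tautological classes into $q(\partial_{g,n})$. By Lemma \ref{lem:Pi} we have $f^{c_0}[t] = [\Pi t] = [t]$. Thus $f^c[t] \equiv [t]$ modulo $q(\partial_{g,n})$, and so
\[[t] \equiv (f^c)^m[t] = 0 \mod q(\partial_{g,n}).\]

Finally, $\Pi\gamma_i = \gamma_i$ since $\Pi$ is idempotent. For $n = 3i$ and $d = 2i$ the inequality $2d > n+6g-6$ says that $i \geq 6g-5$.
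\end{proof}

\section{The incompleteness theorem}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $h = \lfloor (g-1)/5 \rfloor$, so that $5h < g \leq 5h+5$. As $g \geq 81$ we have $h \geq 16$, and hence
\[\binom{h}{3} \geq 35h \geq 30h+25 \geq 6g-5 = i.\]
By Theorem \ref{thm:C} there is a $b \in \partial_{g,n}$ of degree $2i$ with $q(b) = [\gamma_i]$. Then $z = \tilde\gamma_i - b$ satisfies $q(z) = 0$, and by Theorem \ref{thm:B} it does not lie in $\cP_{g,n} + \partial_{g,n}$.
\end{proof}

The same proof applies to every $i$ with $6g-5 \leq i \leq \binom{h}{3}$.

\section{Variants}\label{sec:variants}

Pixton's relations on $M^{ct}_{g,n}$ and $M^{rt}_{g,n}$ are obtained by discarding the graphs which are not of the given type. All of these graphs lie in $\partial_{g,n}$. So the element $z$ of Theorem \ref{thm:A} restricts on both spaces to a relation in cohomology which is not among Pixton's.

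For rational tails one does not need the decomposition theorem, and the range is a little better.

\begin{proposition}
Let $g \geq 66$ and $i = 4g-4$. Then $\gamma_i$ vanishes in $H^*(M^{rt}_{g,3i};\bQ)$, and this is not a consequence of Pixton's relations.
\end{proposition}

\begin{proof}
Put $n = 3i$. The correspondence $c_0$ acts on the Leray spectral sequence of $\cC_g^n \to M_g$, and is zero on all rows but the $n$th. That row vanishes in total degree $4i$, because $M_g$ has rational cohomological dimension $4g-5 < i$ by Harer's theorem \cite{Har}. So $c_0$ acts nilpotently on $H^{4i}(\cC_g^n;\bQ)$. As it fixes the class of $\gamma_i$, this class is zero, and so is its pullback to $M^{rt}_{g,n}$.

For $h = \lfloor (g-1)/5 \rfloor \geq 13$ we have $\binom{h}{3} \geq 22h \geq 20h+16 \geq i$, so Theorem \ref{thm:B} applies.
\end{proof}

Theorem \ref{thm:B} is a statement about the strata algebra, so it applies equally to the Chow form of the conjecture. To refute that form on $M^{rt}_{g,3i}$ it would be enough to show that $\gamma_i$ is rationally equivalent to zero for one $i \leq \binom{\lfloor (g-1)/5 \rfloor}{3}$. Our vanishing arguments use the cohomological dimension of the base, and do not give this.

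\end{document}
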